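\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title{Strong Maximum Principle and Harnack Inequalities for Singular Minimizers of Anisotropic Surface Energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
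\maketitle

\begin{abstract}
This paper establishes the strong maximum principle for boundaries minimizing an elliptic parametric functional, in every dimension and with both boundaries allowed to be singular. The integrand may depend on the position and need not be even or close to the area integrand. The principle follows from a linear Harnack type bound for the distance between two ordered minimizers. For even integrands we also prove that the singular set cannot disconnect a minimizer, and we obtain the Poincar\'e and Harnack inequalities of Bombieri and Giusti. The proofs for the area rely on the monotonicity formula, which is unavailable here. We replace it with a pointwise estimate for a fractional maximal function that couples a local quantity, the deviation from minimality, with a nonlocal interaction between the two minimizers.
\end{abstract}

\section{Introduction}\label{section1}

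Surface energies that depend on the normal direction describe crystalline interfaces and arise as area functionals in Finsler geometry. Their minimizers are smooth outside a small closed set \cite{Alm,SSA}. Singularities do occur, however, and they appear already in $\R^4$ \cite{Mor}, which is also the first dimension of the domain in which the anisotropic Bernstein theorem fails \cite{MY}. This paper is concerned with the functional
\begin{equation}\label{functional}
P_\Phi(E;U)=\int_{U\cap\partial^*E}\Phi(x,\nu_E(x))\dd\Hn(x),
\end{equation}
where $E\subset\R^{n+1}$, $n\geq2$, is a set of locally finite perimeter with reduced boundary $\partial^*E$ and outer normal $\nu_E$. The integrand $\Phi:\R^{n+1}\times\R^{n+1}\to[0,\infty)$ is positively one-homogeneous in the second variable. For some $\Lambda\geq1$ it satisfies
\begin{equation}\label{growth}
\Lambda^{-1}\leq\Phi(x,\nu)\leq\Lambda,\qquad \|\Phi\|_{C^{3,1}(\R^{n+1}\times\mathbb S^n)}\leq\Lambda,
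\end{equation}
\begin{equation}\label{ellipticity}
D^2_\nu\Phi(x,\nu)\tau\cdot\tau\geq\Lambda^{-1}|\tau|^2
\end{equation}
for all $x\in\R^{n+1}$, $\nu\in\mathbb S^n$ and $\tau\perp\nu$. Every smooth elliptic integrand on a manifold has this form in local coordinates. We call $\Phi$ \emph{even} if $\Phi(x,-\nu)=\Phi(x,\nu)$, and \emph{autonomous} if it does not depend on $x$.

By Hopf's maximum principle, two ordered minimizers that touch at a point where both are smooth must agree near that point. The question is whether they can touch at a singular point without agreeing. For the area, this was excluded by Moschen \cite{Mos} and Simon \cite{Sim87}. Ilmanen \cite{Ilm} and Wickramasekera \cite{Wic} later treated stationary hypersurfaces. Simon's proof builds on the work of Bombieri and Giusti \cite{BG}, who showed that an entire area minimizing boundary is indecomposable and deduced Poincar\'e and Harnack inequalities on area minimizing boundaries. All these arguments pass through minimal cones, and hence through the monotonicity formula. By a result of Allard \cite{All}, a monotonicity formula of the classical form essentially characterizes the area.

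For general integrands, Solomon and White \cite{SW} proved the strong maximum principle for even functionals when one of the two hypersurfaces is smooth. When both are singular, the regularity theory of Schoen, Simon and Almgren \cite{SSA} shows that ordered minimizers with no common regular component meet in an $\mathcal H^{n-2}$-null set. The principle is used in this weak form, for instance, in \cite{CGN}. This settles the case $n=2$. As far as we know, for $n\geq3$ it has remained open whether the contact set is empty, and whether the theory of \cite{BG} extends to \eqref{functional}.

We answer the first question for all integrands satisfying \eqref{growth}--\eqref{ellipticity}, and the second for the even ones. We start with the notion of minimizer.

\begin{definition}
Let $A$ have locally finite perimeter in an open set $U$. Its deviation from minimality is
\[
\Psi_\Phi(A;U):=\sup\big\{P_\Phi(A;V)-P_\Phi(F;V):\ V\text{ open},\ A\triangle F\Subset V\Subset U\big\}.
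\]
A set $E\subset\Omega$ is $\Phi$-minimizing in the open set $\Omega$ if $\Psi_\Phi(E;\Omega)=0$.
\end{definition}

We always represent a minimizer by the open set of points near which it has full measure, and we write $\partial E$ for its boundary relative to $\Omega$. The regular set $\Reg E$ consists of the points of $\partial E$ near which $E$ is, after a rotation, the subgraph of a $C^1$ function. We put $\Sing E:=\partial E\setminus\Reg E$. Our first result is the strong maximum principle.

\begin{theorem}\label{SMP}
Let $E\subset G$ be $\Phi$-minimizing in $\Omega$ under assumptions \eqref{growth}--\eqref{ellipticity}, and let $x_0\in\partial E\cap\partial G$. Then $\Reg E$ and $\Reg G$ have a common connected component whose closure contains $x_0$. In particular,
\[
\Reg E\cap\Reg G=\emptyset\quad\Longrightarrow\quad\partial E\cap\partial G=\emptyset .
\]
If $\Phi$ is even, then $E=G$ in a neighbourhood of $x_0$.
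\end{theorem}

To state a quantitative version, we record the scale at which a point is regular.

\begin{definition}\label{regular}
A point $x\in\partial E$ is $\rho$-regular if $B_{2\rho}(x)\subset\Omega$ and, after a rigid motion taking $x$ to the origin,
\[
E\cap\{(y,t)\in\R^n\times\R:|y|<\rho,\ |t|<\rho\}=\{(y,t):|y|<\rho,\ -\rho<t<\varphi(y)\}
\]
for a $C^2$ function $\varphi$ with $\varphi(0)=0$, $D\varphi(0)=0$ and $|D^2\varphi|\leq1/\rho$.
\end{definition}

\begin{theorem}\label{Distance}
There are constants $\kappa\in(0,1)$ and $C$, depending only on $n$ and $\Lambda$, with the following property. Let $E\subset G$ be $\Phi$-minimizing in $B_R(x_0)$ under assumptions \eqref{growth}--\eqref{ellipticity}, with $R\leq1$. Suppose that $B_\eps(x_0)$ meets both $\partial E$ and $\partial G$ for some $\eps\in(0,\kappa R]$. Then there is a $\kappa R$-regular point $x\in\partial E\cap B_{R/2}(x_0)$ such that
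\begin{equation}\label{Distance-est}
\dist(x,\partial G)\leq C\eps .
\end{equation}
\end{theorem}

Parallel half-spaces show that the linear dependence on $\eps$ is optimal. When the integrand is even, the same method applies to two sheets of a single minimizer.

\begin{theorem}\label{Connected}
Let $\Phi$ be even and satisfy \eqref{growth}--\eqref{ellipticity}. There is $\gamma_0\equiv\gamma_0(n,\Lambda)\in(0,1)$ such that, if $E$ is $\Phi$-minimizing in $B_R(x_0)$ with $R\leq1$, then at most one connected component of $\Reg E\cap B_R(x_0)$ meets $B_{\gamma_0R}(x_0)$.
\end{theorem}

This yields the anisotropic form of the inequalities of Bombieri and Giusti. We write $\nabla$ and $\Div_M$ for the gradient and the divergence on $M=\Reg E$. Let $\mathbf a(x):T_xM\to T_xM$ be measurable linear maps with
\begin{equation}\label{coef}
\mathbf a\tau\cdot\tau\geq\Lambda_1^{-1}|\tau|^2,\qquad|\mathbf a|\leq\Lambda_1 .
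\end{equation}
Subsolutions and supersolutions of $\Div_M(\mathbf a\nabla f)=0$ are locally Lipschitz functions on $M$ that satisfy the corresponding inequality against test functions with compact support in $M$. Nothing is imposed on the singular set.

\begin{theorem}\label{Harnack}
Let $\Phi$ be even and satisfy \eqref{growth}--\eqref{ellipticity}. Let $E$ be $\Phi$-minimizing in $B_R(x_0)$ with $R\leq1$ and $x_0\in\partial E$, and put $M=\Reg E$. There is $\gamma_1\equiv\gamma_1(n,\Lambda)\in(0,1)$ such that the following statements hold.
\begin{itemize}
\item Every locally Lipschitz function $f$ on $M$ satisfies, with $C\equiv C(n,\Lambda)$,
\begin{equation}\label{Poincare}
\inf_{k\in\R}\left(\int_{M\cap B_{\gamma_1R}(x_0)}|f-k|^{\frac n{n-1}}\dd\Hn\right)^{\frac{n-1}n}\leq C\int_{M\cap B_R(x_0)}|\nabla f|\dd\Hn .
\end{equation}
\item Under \eqref{coef}, there are $q\in(0,1]$ and $C$, depending only on $n$, $\L$\!\!$\Lambda$ and $\Lambda_1$, such that every nonnegative supersolution satisfies
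\begin{equation}\label{weakHarnack}
\left(\fint_{M\cap B_{\gamma_1R}(x_0)}f^q\dd\Hn\right)^{\frac1q}\leq C\inf_{M\cap B_{\gamma_1R}(x_0)}f .
\end{equation}
If $f$ is a bounded nonnegative solution, the left side can be replaced by $\sup_{M\cap B_{\gamma_1R}(x_0)}f$.
\end{itemize}
\end{theorem}

For autonomous integrands, scaling removes the restriction $R\leq1$ from all our statements. We then obtain rigidity results for entire minimizers.

\begin{corollary}\label{Entire}
Let $\Phi$ be even, autonomous and satisfy \eqref{growth}--\eqref{ellipticity}. Let $E$ be $\Phi$-minimizing in $\R^{n+1}$ with $\partial E\neq\emptyset$.
\begin{itemize}
\item[(i)] The set $\Reg E$ is connected.
\item[(ii)] If $G\supset E$ is $\Phi$-minimizing in $\R^{n+1}$ and $\partial G\neq\emptyset$, then $|(G\setminus E)\cap B_R|=o(R^{n+1})$ as $R\to\infty$.
\item[(iii)] If $E$ is the subgraph of $u\in C^2(\R^n)$ and $\partial_1u,\dots,\partial_{n-1}u$ are bounded, then $u$ is affine.
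\end{itemize}
\end{corollary}

\begin{remark}
Evenness is used only to know that the complement of a minimizer minimizes the same functional. We do not know whether Theorem \ref{Connected} holds without it. Our arguments use minimality, and we make no claim about merely stationary hypersurfaces.
\end{remark}

Our maximal function has a counterpart in the potential theory of mixed local and nonlocal equations. Extending the maximal function method of Kuusi and Mingione \cite{KuMi}, Ma, Xiong and Zhang \cite{MXZ} place a local average and a nonlocal tail under one fractional supremum. They weight the tail with an extra power of the radius, so that both terms are bounded by a small multiple of the supremum, which can then be absorbed. We write our decay estimate in their weighted form, although we use no theorem of \cite{MXZ}.

The functional \eqref{functional} is local, but a nonlocal term appears as soon as one minimizer is translated across the other. For $E\subset G$ we set
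\[
\mathcal D_\eps(U):=\fint_{B_\eps(0)}\Psi_\Phi\big(E\cap(G+h);U\big)\dd h,\qquad
\mathcal I_\eps(U):=\int_{U\cap E}\frac{|B_\eps(y)\setminus G|}{|B_\eps|}\dd y .
\]
The local term $\mathcal D_\eps$ measures the energy saved by rounding off the corners that the translation creates. The interaction $\mathcal I_\eps$ plays the part of the tail. For $0<r<R$ and $0<\eps\leq(R-r)/20$, put
\[
X(\eps,r):=\frac1{R^n}\left[\mathcal D_\eps(B_r(x_0))+\left(\frac{R-r}{\eps}\right)^{\frac12}\frac{\mathcal I_\eps(B_r(x_0))}{R-r}\right].
\]
The nonlocal fractional maximal function of order $\beta\geq0$ of the pair is
\[
\mathfrak M_\beta(E,G)(x_0,R):=\sup_{0<r<R}\ \sup_{0<\eps\leq(R-r)/20}\left(\frac{R-r}\eps\right)^\beta X(\eps,r).
\]
Translation produces no corners where the two boundaries are flat and parallel. The following condition rules out such regions.

\begin{definition}
Let $\delta\in(0,1)$. The pair $E\subset G$ is $\delta$-separated in a ball $B$ if $\dist(x,\partial G)>\delta\rho$ whenever $x\in\partial E$ is $\rho$-regular and $B_{2\rho}(x)\subset B$.
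\end{definition}

This condition does not by itself forbid contact at singular points. The next theorem shows that it does so a posteriori.

\begin{theorem}\label{Maximal}
Let $E\subset G$ be $\Phi$-minimizing and $\delta$-separated in $B_R(x_0)$ under assumptions \eqref{growth}--\eqref{ellipticity}, with $R\leq1$. Then for every $\beta\geq0$,
\begin{equation}\label{Maximal-est}
\mathfrak M_\beta(E,G)(x_0,R)\leq C(n,\Lambda,\delta,\beta).
\end{equation}
Moreover, there is $\gamma\equiv\gamma(n,\Lambda,\delta)\in(0,1)$ such that $B_{\gamma R}(x_0)$ does not meet both $\partial E$ and $\partial G$.
\end{theorem}

Comparing a minimizer with translates through unions and intersections is a classical idea. It was used quantitatively, for nonlocal perimeters, in \cite{SV,CSV}. The passage to a Jacobi field in Lemma \ref{Jacobi} follows Simon \cite{Sim87}, and the derivation of Theorem \ref{Harnack} from Theorem \ref{Connected} follows \cite{BG}. The main new step is Theorem \ref{Maximal}, which takes the place of tangent cones and dimension reduction.

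The paper is arranged as follows. Section \ref{section2} contains auxiliary facts and the regularity theory that we need. Section \ref{section3} proves the comparison estimates. Theorem \ref{Maximal} is proved in Section \ref{section4}, and the remaining results in Section \ref{section5}.

\section{Preliminaries}\label{section2}

All integrands below satisfy \eqref{growth}--\eqref{ellipticity}. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$ and $\Lambda$. The class of integrands is invariant under rigid motions, under $\nu\mapsto-\nu$, and under the rescalings $\Phi(x_0+rx,\nu)$ with $r\leq1$. The complement of a $\Phi$-minimizing set minimizes the functional with integrand $\Phi(x,-\nu)$.

\subsection{Auxiliary results}

The formulas for the reduced boundaries of unions and intersections \cite[Chapter 16]{Mag} give
\begin{equation}\label{submod}
P_\Phi(A\cap F;U)+P_\Phi(A\cup F;U)\leq P_\Phi(A;U)+P_\Phi(F;U).
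\end{equation}
Applied to the competitor $(F\cap B_t)\cup(A\setminus B_t)$, they also give, for concentric balls and almost every $t<r$,
\begin{equation}\label{paste}
P_\Phi(A;B_t)\leq P_\Phi(F;B_t)+\Psi_\Phi(A;B_r)+\Lambda\Hn\big((A\triangle F)\cap\partial B_t\big).
\end{equation}
Competitors in disjoint balls $B^1,\dots,B^k\subset U$ can be used simultaneously, so
\begin{equation}\label{superadd}
\sum_{i=1}^k\Psi_\Phi(A;B^i)\leq\Psi_\Phi(A;U).
\end{equation}

\begin{lemma}\label{lsc}
Let $A_j$ and $A$ have locally finite perimeter in a ball $B_r$. If $A_j\to A$ in $L^1_{\rm loc}(B_r)$ and $\Phi_j\to\Phi$ locally uniformly, then $\Psi_\Phi(A;B_r)\leq\liminf_j\Psi_{\Phi_j}(A_j;B_r)$.
\end{lemma}

\begin{proof}
Pass to a subsequence that realizes the lower limit and satisfies $\Hn((A_j\triangle A)\cap\partial B_t)\to0$ for almost every $t$. Given $F$ with $A\triangle F\Subset B_r$, apply \eqref{paste} to $A_j$ and $F$ with a generic $t$ close to $r$. The lower semicontinuity of $P_\Phi$ gives $P_\Phi(A;B_t)-P_\Phi(F;B_t)\leq\lim_j\Psi_{\Phi_j}(A_j;B_r)$.
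\end{proof}

In particular, on balls the integrand in the definition of $\mathcal D_\eps$ is lower semicontinuous in $h$. For a vector measure $\mu$ we write $\int_V\Phi(x,\mu):=\int_V\Phi(x,\mathrm d\mu/\mathrm d|\mu|)\dd|\mu|$.

\begin{lemma}\label{split}
Let $E$ be $\Phi$-minimizing in $\Omega$, let $Z$ be a Borel set and let $V\Subset\Omega$ be open. If $g$ is an integer valued $BV$ function with compact support in $V$, then
\begin{equation}\label{split-est}
P_\Phi(E;V\cap Z)\leq\int_V\Phi\big(x,-D1_E\res Z-Dg\big).
\end{equation}
In particular, every set $A$ with $D1_A=D1_E\res Z$ in $\Omega$ is $\Phi$-minimizing in $\Omega$.
\end{lemma}

\begin{proof}
Minimality and the coarea formula give
\[
P_\Phi(E;V)\leq P_\Phi(\{1_E+g\geq1\};V)\leq\int_V\Phi(x,-D1_E-Dg).
\]
Since $\Phi(x,\cdot)$ is subadditive, the last integral is at most $P_\Phi(E;V\setminus Z)$ plus the right side of \eqref{split-est}. For the last assertion, take $g=1_F-1_A$ with $F$ a competitor for $A$.
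\end{proof}

\subsection{Regularity for minimizers}

The next lemma collects the results that we take from the literature. Part (ii) and the $\eps$-regularity theorem behind part (iii) are in \cite{SSA}; see also \cite{Fig}. For the density and compactness statements, see \cite[Section 2]{DPM}.

\begin{lemma}\label{known}
Let $E$ be $\Phi$-minimizing in $\Omega$.
\begin{itemize}
\item[(i)] If $B_r(x)\subset\Omega$, then $\Hn(\partial E\cap B_r(x))\leq Cr^n$. Moreover, $|E\cap B_r(x)|\geq cr^{n+1}$ if $x\in\overline E$, $|B_r(x)\setminus E|\geq cr^{n+1}$ if $x\notin E$, and $\Hn(\partial E\cap B_r(x))\geq cr^n$ if $x\in\partial E$.
\item[(ii)] $\Reg E$ is a $C^3$ hypersurface, and $\Sing E$ is relatively closed with $\mathcal H^{n-2}(\Sing E)=0$.
\item[(iii)] Let $E_j$ be $\Phi_j$-minimizing in $\Omega$. Along a subsequence, $\Phi_j\to\Phi_\infty$ in $C^3_{\rm loc}(\R^{n+1}\times\mathbb S^n)$ and $E_j\to E_\infty$ in $L^1_{\rm loc}(\Omega)$, where $E_\infty$ is $\Phi_\infty$-minimizing. The boundaries converge locally in the Hausdorff sense, and $\Hn\res\partial E_j\rightharpoonup\Hn\res\partial E_\infty$. Near each point of $\Reg E_\infty$, the sets $E_j$ are eventually subgraphs of functions that converge in $C^2$.
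\end{itemize}
\end{lemma}

Convergence of minimizers is always meant in the sense of (iii). We will also use that a closed $\mathcal H^{m-1}$-null set does not disconnect a connected open subset of $\R^m$.

Two facts follow from (iii) and Definition \ref{regular}. Suppose that $E_j\to E$ and $\partial E_j\ni x_j\to x\in\Omega$.
\begin{itemize}
\item[(R1)] If $x$ is $2\rho$-regular for $E$, then $x_j$ is $\rho$-regular for $E_j$ when $j$ is large.
\item[(R2)] If every $x_j$ is $\rho$-regular for $E_j$, then $x\in\Reg E$, by the Arzel\`a--Ascoli theorem.
\end{itemize}

\begin{lemma}\label{mostregular}
For every $\eta>0$ there is $\vartheta\equiv\vartheta(n,\Lambda,\eta)\in(0,\frac12)$ with the following property. Let $E$ be $\Phi$-minimizing in $B_{2r}(x)$, where $r\leq1$ or $\Phi$ is autonomous. Then the points of $\partial E\cap B_r(x)$ that are not $\vartheta r$-regular form a set of $\Hn$-measure at most $\eta r^n$.
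\end{lemma}

\begin{proof}
We may take $B_r(x)=B_1$. Suppose that $E_j$ violates the claim with $\vartheta=1/j$, and let $E_j\to E$. Cover $\Sing E\cap\overline B_1$ by a finite union $N$ of open balls in $B_2$ with radii $r_i$. By Lemma \ref{known}, we can make $\sum r_i^n$ so small that $\Hn(\partial E_j\cap N)\leq\eta$ for all $j$. Then there are points $x_j\in\partial E_j\cap B_1\setminus N$ that are not $1/j$-regular. They accumulate at a point of $\Reg E$, which contradicts (R1).
\end{proof}

The next two lemmas concern the known case in which one of the boundaries is smooth; compare \cite{SW,DPM}. We include proofs because $\Phi$ need not be even.

\begin{lemma}\label{halfspace}
Let $\Phi$ be autonomous, and let $F$ be $\Phi$-minimizing in $\R^{n+1}$ with $\partial F\neq\emptyset$. Suppose that $F$ or its complement contains a half-space, or that $\partial F$ contains a hyperplane. Then $F$ is a half-space.
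\end{lemma}

\begin{proof}
\emph{Step 1. If $F$ or its complement contains an open half-space $H$, and $\partial F$ meets $\partial H$, then $\partial H\subset\partial F$.}

Passing to the complement if necessary, we may assume that $H=\{(y,t):t<0\}\subset F$. If the claim fails, then after a horizontal translation we have $B_{2a}\subset F$ for some $a>0$, and there is $z\in\partial F\cap\partial H$ with $b:=|z|\geq2a$. Put
\[
J(\xi):=\Phi(-\xi,1),\qquad \psi(y):=s\big(e^{-k|y|^2}-e^{-4kb^2}\big).
\]
Choose first $k$ large and then $s>0$ small. By \eqref{ellipticity}, we obtain $\Div DJ(D\psi)>0$ and $\psi<a$ on $\{a\leq|y|\leq3b\}$. We also choose $s$ so that the graph $\Gamma$ of $\psi$ over this annulus satisfies $\Hn(\Gamma\cap\partial F)=0$.

Let $V:=\{a<|y|<3b,\ t<\psi(y)\}$ and $W:=V\setminus F$. Then $W\subset\{\sqrt3a\leq|y|\leq2b,\ 0\leq t<a\}$, and $|W|>0$ because $z\in V$. The field $Y:=D\Phi(-D\psi(y),1)$ has negative divergence. It satisfies $Y\cdot\nu\leq\Phi(\nu)$ for all $\nu$, with equality for the upward normal of $\Gamma$. Hence, for a large ball $B$,
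\[
0>\int_W\Div Y\geq\int_{\Gamma\setminus F}\Phi(\nu_V)\dd\Hn-P_\Phi(F;V)=P_\Phi(F\cup W;B)-P_\Phi(F;B).
\]
This contradicts minimality.

\emph{Step 2. If $\partial F$ contains a hyperplane $\Pi$, then $\Pi\subset\Reg F$.}

The set $\Pi\setminus\Sing F$ is connected, and $\partial F=\Pi$ near each of its points. Thus $F=H$ near this set, where $H$ is one of the two open half-spaces bounded by $\Pi$. Let $H'$ be the other one, and put $F':=F\cap H'$ and $F'':=F\cup H'$. Then
\[
D1_{F'}=D1_F\res H',\qquad D1_{F''}=D1_F\res H,
\]
so both sets are minimizing by Lemma \ref{split}. Neither of their boundaries contains $\Pi$. By Step 1, neither boundary meets $\Pi$. Hence $F=H$ near $\Pi$.

\emph{Step 3. Conclusion.}

Take $R_j\to\infty$ with $F/R_j\to F_\infty$. Then $0\in\partial F_\infty$, and $F_\infty$ satisfies the hypothesis of the lemma with a hyperplane through the origin. Steps 1 and 2 give $0\in\Reg F_\infty$. By (R1), there is $\rho>0$ such that a fixed point of $\partial F$ is $\rho R_j$-regular for all large $j$. Therefore $F$ is a half-space.
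\end{proof}

\begin{lemma}\label{onesmooth}
Let $E\subset G$ be $\Phi$-minimizing, and let $x\in\partial E\cap\partial G$ be a regular point of one of them. Then $E=G$ near $x$.
\end{lemma}

\begin{proof}
Any blow-up of the other set at $x$ contains a half-space or is contained in one. It is therefore a half-space by Lemma \ref{halfspace}. By Lemma \ref{known}(iii), the point $x$ is regular for both sets. Near $x$ they are ordered subgraphs of solutions to the same Euler--Lagrange equation, and the classical strong maximum principle applies.
\end{proof}

The Sobolev inequality on a minimizer needs no monotonicity formula. The argument goes back to \cite{BDM}.

\begin{lemma}\label{Sobolev}
Let $E$ be $\Phi$-minimizing in $B=B_r(x)$ and put $M=\Reg E$.
\begin{itemize}
\item[(i)] If $f\in BV_{\rm loc}(M)$ is bounded and vanishes outside a compact subset of $B$, then $\|f\|_{L^{n/(n-1)}(M)}\leq C|\nabla f|(M)$.
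\item[(ii)] Under \eqref{coef}, every bounded nonnegative subsolution $v$ satisfies, for every $q>0$,
\begin{equation}\label{localmax}
\sup_{M\cap B_{r/2}(x)}v\leq C(n,\Lambda,\Lambda_1,q)\left(r^{-n}\int_Mv^q\dd\Hn\right)^{\frac1q}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $S\Subset M$ have finite perimeter $p$ in $M$. By the Federer--Fleming isoperimetric inequality \cite[Section 30]{Sim83}, there is an integral $n$-current $T$ with the same boundary as $S$ and with mass at most $Cp^{n/(n-1)}$. After projecting onto a closed ball containing $S$, we may assume that $T$ has compact support in $B$. The cycle $T-S$ is the boundary of an integer valued $BV$ function $g$ with compact support in $B$. Now \eqref{split-est} with $Z=S$ gives $\Hn(S)\leq Cp^{n/(n-1)}$. The coarea formula then proves (i) for $f$ with compact support in $M$.

Let $K\subset B$ be compact. Cover $\Sing E\cap K$ by finitely many balls centred on this set with $\sum r_i^{n-2}<1/k$, and take the minimum of the corresponding radial cut-off functions. By Lemma \ref{known}, this gives Lipschitz functions $0\leq\zeta_k\leq1$ such that
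\begin{equation}\label{cutoff}
\zeta_k=0\ \text{ near }\Sing E\cap K,\qquad\zeta_k\to1\ \text{ on }M,\qquad\int_M\big(|\nabla\zeta_k|+|\nabla\zeta_k|^2\big)\dd\Hn\to0 .
\end{equation}
Applying the previous case to $f\zeta_k$ proves (i).

For (ii), test with $v^m\phi^2\zeta_k^2$, where $m\geq1$ and $\phi\in C_c^1(B)$, and let $k\to\infty$. Since $v$ is bounded, this gives the usual Caccioppoli inequalities with the ambient cut-off function $\phi$. Together with (i) and the upper area bound, they yield \eqref{localmax} by Moser's iteration.
\end{proof}

Finally, let $\Phi$ be autonomous. On $M=\Reg E$ the Euler--Lagrange equation reads $\Div_MD\Phi(\nu_E)=0$. Its linearization under a variation with normal speed $f$ is the Jacobi equation (see \cite{CvdM})
\begin{equation}\label{Jacobi-eq}
\Div_M(\mathbf a\nabla f)+\operatorname{tr}(\mathbf a\,\mathrm{II}^2)f=0,\qquad\mathbf a:=D^2\Phi(\nu_E)|_{TM},
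\end{equation}
where $\mathrm{II}$ is the shape operator. Here $\mathbf a$ satisfies \eqref{coef} with $\Lambda_1\equiv\Lambda_1(n,\Lambda)$, and $\operatorname{tr}(\mathbf a\,\mathrm{II}^2)\geq\Lambda^{-1}|\mathrm{II}|^2$. Hence nonnegative solutions of \eqref{Jacobi-eq} are supersolutions of $\Div_M(\mathbf a\nabla f)=0$.

\section{Comparison estimates and applications}\label{section3}

We first bound each of the two terms in $\mathfrak M_\beta$ by the other at a larger scale. We then study the regions in which the pair fails to be separated.

\subsection{Comparison between $E$ and the translates of $G$}

The first estimate holds for every ordered pair of minimizers. Balls written without a centre are concentric with $B_R$.

\begin{lemma}\label{DbyI}
Let $E\subset G$ be $\Phi$-minimizing in $B_R$ with $R\leq1$. Let $0<r<R$, $d:=R-r$ and $0<\eps\leq d/20$. Then
\[
\mathcal D_\eps(B_r)\leq\frac Cd\,\mathcal I_{3\eps}(B_{r+d/2}).
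\]
\end{lemma}

\begin{proof}
Fix $|h|<\eps$ and put
\[
G_h:=G+h,\qquad A:=E\cap G_h,\qquad m(t):=\Lambda\Hn\big((E\setminus G_h)\cap\partial B_t\big).
\]
The set $G_h$ is minimizing in $B_{R-\eps}$ for the integrand $\Phi_h(x,\nu):=\Phi(x-h,\nu)$. Compare it with $E\cup G_h$ by means of \eqref{paste}, and then use \eqref{submod}. For almost every $t\in(r,r+d/4)$ this gives
\begin{equation}\label{DbyI-1}
P_{\Phi_h}(A;B_t)\leq P_{\Phi_h}(E;B_t)+m(t).
\end{equation}

To replace $\Phi_h$ by $\Phi$, consider the compact set
\[
Z:=\{y\in\overline E\cap\overline B_{r+d/4}:\overline B_\eps(y)\not\subset G\}.
\]
We have $A=E$ in $B_t\setminus Z$. Let $y_1,\dots,y_k$ be a maximal family of points of $Z$ with mutual distances at least $2\eps$. The balls $B_{2\eps}(y_i)$ cover $Z$. By Lemma \ref{known}(i), the perimeters of $E$, of $G_h$, and hence of $A$, are at most $Ck\eps^n$ on $Z$.

On the other hand, the balls $B_\eps(y_i)$ are disjoint, and $|E\cap B_\eps(y_i)|\geq c\eps^{n+1}$. For $y\in B_\eps(y_i)$, the ball $B_{3\eps}(y)$ contains a ball of radius $\eps$ centred outside $G$, so $|B_{3\eps}(y)\setminus G|\geq c\eps^{n+1}$. Therefore
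\[
k\eps^{n+1}\leq C\mathcal I_{3\eps}(B_{r+d/2}).
\]
Since $|\Phi-\Phi_h|\leq\Lambda\eps$ on unit vectors, \eqref{DbyI-1} becomes
\begin{equation}\label{DbyI-2}
P_\Phi(A;B_t)\leq P_\Phi(E;B_t)+m(t)+C\mathcal I_{3\eps}(B_{r+d/2}).
\end{equation}

Now let $A\triangle F\Subset B_r$. The minimality of $E$ and \eqref{paste} give $P_\Phi(E;B_t)\leq P_\Phi(F;B_t)+m(t)$ for almost every $t\in(r,r+d/4)$. Insert this into \eqref{DbyI-2}, average in $t$, and take the supremum over $F$. We obtain
\[
\Psi_\Phi(A;B_r)\leq\frac{8\Lambda}d\big|(E\setminus G_h)\cap B_{r+d/2}\big|+C\mathcal I_{3\eps}(B_{r+d/2}).
\]
The average over $|h|<\eps$ of the volume on the right equals $\mathcal I_\eps(B_{r+d/2})$, which is at most $3^{n+1}\mathcal I_{3\eps}(B_{r+d/2})$. Since $d\leq1$, the lemma follows.
\end{proof}

For a separated pair, every place where the two boundaries come close contributes a definite amount to the local term.

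\begin{lemma}\label{cell}
For every $\delta\in(0,1)$ there are $L\geq16$ and $c_1>0$, depending only on $n$, $\Lambda$ and $\delta$, with the following property. Let $E\subset G$ be $\Phi$-minimizing and $\delta$-separated in $B_{3L\eps}(y)$, where $L\eps\leq1$. If $B_\eps(y)$ meets both $\partial E$ and $\partial G$, then
\[
\mathcal D_{L\eps}(B_{L\eps}(y))\geq c_1\eps^n .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{mostregular}, we can fix $\rho_1\equiv\rho_1(n,\Lambda)\leq1/16$ as follows. For every minimizer in $B_3$, the boundary points in $B_{1/8}$ that are not $\rho_1$-regular have smaller measure than an $n$-disc of radius $1/16$. Set $L:=6/(\delta\rho_1)$.

After rescaling, $y=0$ and $\eps=1/L$. If no $c_1$ exists, there are $\Phi_j$ and $\delta$-separated pairs $E_j\subset G_j$ in $B_3$ whose boundaries meet $B_{1/L}$ and which satisfy
\[
\int_{B_1}\Psi_{\Phi_j}\big(E_j\cap(G_j+h);B_1\big)\dd h\to0 .
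\]
Pass to limits $\Phi$, $E$ and $G$. Both limit boundaries meet $\overline B_{1/L}$. By Lemma \ref{lsc} and Fatou's lemma, $E\cap(G+h)$ is $\Phi$-minimizing in $B_1$ for almost every $h\in B_1$. By Lemma \ref{lsc} again, this holds for every $h\in B_1$.

Take any $a\in\Reg E\cap B_{1/2}$ and $b\in\Reg G\cap B_{1/2}$, and put $h=a-b$. Such points exist by Lemma \ref{known}. If $\nu_E(a)\neq\pm\nu_G(b)$, then $\partial E$ and $\partial G+h$ cross transversally at $a$. The minimizer $E\cap(G+h)$ then has an $(n-1)$-dimensional edge of singular points, which contradicts Lemma \ref{known}(ii).

Fixing $b$, we conclude that $\nu_E=\pm e$ on $\Reg E\cap B_{1/2}$ for a single unit vector $e$. Hence $1_E$ depends only on $x\cdot e$ in $B_{1/2}$, and $\partial E\cap B_{1/2}$ is a union of parallel discs.

Let $x\in\partial E\cap\overline B_{1/L}$. By the choice of $\rho_1$, the disc through $x$ contains a $\rho_1$-regular point of $B_{1/8}$. Translating along the disc, we see that $x$ itself is $\rho_1$-regular. By (R1), there are $\rho_1/2$-regular points $x_j\in\partial E_j$ converging to $x$. For large $j$ they satisfy
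\[
\dist(x_j,\partial G_j)\leq\frac3L=\frac{\delta\rho_1}2 .
\]
This contradicts the separation of $E_j\subset G_j$.
\end{proof}

Summing these contributions gives a reverse estimate with an additional factor $\eps$.

\begin{lemma}\label{IbyD}
Let $E\subset G$ be $\Phi$-minimizing and $\delta$-separated in $B_R$ with $R\leq1$, and let $L$ be as in Lemma \ref{cell}. If $0<r<R$, $d:=R-r$ and $0<\eps\leq d/(40L)$, then
\[
\mathcal I_\eps(B_r)\leq C(n,\Lambda,\delta)\,\eps\,\mathcal D_{L\eps}(B_{r+d/2}).
\]
\end{lemma}

\begin{proof}
Let $Z:=\{y\in E\cap B_r:B_\eps(y)\not\subset G\}$. Choose a maximal family $y_1,\dots,y_k\in Z$ with mutual distances at least $2L\eps$. Then
\[
\mathcal I_\eps(B_r)\leq|Z|\leq Ck(L\eps)^{n+1}.
\]
Each ball $B_\eps(y_i)$ meets $E$ and the complement of $G$, so it meets both boundaries. The balls $B_{L\eps}(y_i)$ are disjoint and lie in $B_{r+d/2}$, and $B_{3L\eps}(y_i)\subset B_R$. Lemma \ref{cell} and \eqref{superadd} give $kc_1\eps^n\leq\mathcal D_{L\eps}(B_{r+d/2})$, and the claim follows.
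\end{proof}

\subsection{Comparison between $E$ and $G$ near regular points}

Where the pair is not separated, the distance between the boundaries is approximately a Jacobi field.

\begin{lemma}\label{Jacobi}
Let $E_j\subset G_j$ be $\Phi_j$-minimizing in balls that exhaust $\R^{n+1}$. Suppose that $E_j\to E$, $G_j\to G$ and $\Phi_j\to\Phi$, with $\Phi$ autonomous, and let $0<\eps_j\to0$. Then there is $f:\Reg E\to[0,\infty]$ such that, along a subsequence,
\begin{equation}\label{Jacobi-lim}
\frac{\dist(x_j,\partial G_j)}{\eps_j}\to f(x)\qquad\text{whenever }\ \partial E_j\ni x_j\to x\in\Reg E .
\end{equation}
On each component of $\Reg E$, either $f\equiv\infty$ or $f$ is a $C^2$ solution of \eqref{Jacobi-eq}.
\end{lemma}

\begin{proof}
By a diagonal argument it suffices to work near one point $x\in\Reg E$. If $x\notin\partial G$, then $f\equiv\infty$ near $x$.

If $x\in\partial G$, Lemma \ref{onesmooth} shows that near $x$, in suitable coordinates, $E$ and $G$ are the subgraph of the same function $\varphi$. Thus $E_j$ and $G_j$ are subgraphs of functions $\varphi_j\leq\psi_j$ over a fixed disc, and both functions converge to $\varphi$ in $C^2$. Subtracting their Euler--Lagrange equations, we find that $w_j:=(\psi_j-\varphi_j)/\eps_j\geq0$ solves
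\[
\Div(a_jDw_j+b_jw_j)=c_j\cdot Dw_j+e_jw_j .
\]
The coefficients are uniformly Lipschitz. With $J(\xi)=\Phi(-\xi,1)$, we have $a_j\to D^2J(D\varphi)$ uniformly. Moreover $b_j,c_j,e_j\to0$, because $\Phi$ is autonomous.

By the Harnack inequality and the Schauder estimates \cite[Chapter 8]{GT}, a subsequence of $w_j$ either tends to $\infty$ locally uniformly, or converges in $C^1_{\rm loc}$ to a $C^2$ solution $w$ of $\Div(D^2J(D\varphi)Dw)=0$. In the first case $f\equiv\infty$. In the second case \eqref{Jacobi-lim} holds with $f=w/\sqrt{1+|D\varphi|^2}$. This is the normal speed of the vertical variation $w$, so it solves \eqref{Jacobi-eq}.
\end{proof}

As an application, closeness of the boundaries passes from one regularity scale to the next with no loss in the distance.

\begin{lemma}\label{propagate}
There is $\delta_0\equiv\delta_0(n,\Lambda)\in(0,\frac14)$ with the following property. Let $\rho\leq\delta_0$, and let $E\subset G$ be $\Phi$-minimizing in $B_{\rho/\delta_0}(x)$. Suppose that $x\in\partial E$ is $\rho$-regular and that $\dist(x,\partial G)\leq\eps$ for some $\eps\in(0,\delta_0\rho]$. Then there is a $2\rho$-regular point $x'\in\partial E\cap B_{\rho/\delta_0}(x)$ with $\dist(x',\partial G)\leq\eps$.
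\end{lemma}

\begin{proof}
Suppose that the statement fails with $\delta_0=1/j$ for every large $j$. Rescale so that $x=0$ and $\rho=1$. We obtain minimizers $E_j\subset G_j$ in $B_j$ and numbers $0<\eps_j\leq1/j$ such that $0$ is $1$-regular for $E_j$, $\dist(0,\partial G_j)\leq\eps_j$, and
\begin{equation}\label{propagate-1}
\dist(x',\partial G_j)>\eps_j\qquad\text{for every $2$-regular point }x'\in\partial E_j .
\end{equation}
The original radii tend to zero, so any limit of the rescaled integrands is autonomous. Let $E$ and $f$ be as in Lemma \ref{Jacobi}. By (R2), we have $0\in\Reg E$ and $f(0)\leq1$. The set $E$ is not a half-space, since otherwise (R1) would contradict \eqref{propagate-1} at $x'=0$.

We claim that $m:=\inf f<1$. If not, $f$ attains its minimum $1$ at the origin. By the strong minimum principle, $f\equiv1$ on the component $\Sigma$ of $\Reg E$ through $0$. Then \eqref{Jacobi-eq} gives $\mathrm{II}=0$ on $\Sigma$, so $\Sigma$ lies in a hyperplane $\Pi$. It is open and closed in the connected set $\Pi\setminus\Sing E$. Hence $\Pi\subset\partial E$, and $E$ is a half-space by Lemma \ref{halfspace}. This contradiction proves the claim.

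The function $v:=(1-f)_+$ is a subsolution on $\Reg E$ with supremum $1-m>0$. For all large $r$, it exceeds $(1-m)/2$ somewhere in $B_{r/2}$. Thus \eqref{localmax} with $q=1$ gives
\[
\Hn(\{f<1\}\cap B_r)\geq c_2r^n,\qquad c_2\equiv c_2(n,\Lambda)>0 .
\]
Apply Lemma \ref{mostregular} with $\eta=c_2/2$ and $r$ large. We find a $4$-regular point $y\in\partial E$ with $f(y)<1$. By (R1) and \eqref{Jacobi-lim}, points $y_j\in\partial E_j$ converging to $y$ violate \eqref{propagate-1} for large $j$.
\end{proof}

\section{Pointwise estimates of the nonlocal fractional maximal function}\label{section4}

We now combine Lemmas \ref{DbyI} and \ref{IbyD}. Only the second contains a small factor, and the weight in the definition of $X$ distributes it between the two terms.

\begin{proof}[Proof of Theorem \ref{Maximal}]
All balls are centred at $x_0$ unless indicated. Given $0<r<R$ and $\eps>0$, we write
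\[
d:=R-r,\qquad\lambda:=\frac\eps d,\qquad r':=r+\frac d2 .
\]
Let $\lambda\leq1/20$. By \eqref{submod} and Lemma \ref{known}(i), we have $\mathcal D_\eps(B_r)\leq CR^n$. For $|h|<\eps$ we also have
\[
|B_r\cap E\setminus(G+h)|\leq|B_r\cap G\setminus(G+h)|\leq\eps\,\Hn(\partial G\cap B_R),
\]
so that $\mathcal I_\eps(B_r)\leq C\eps R^n$. Consequently
\begin{equation}\label{Max-1}
X(\eps,r)\leq C\qquad\text{whenever }\lambda\leq\tfrac1{20}.
\end{equation}

Now let $\lambda\leq1/(40L)$. Lemma \ref{DbyI} gives
\[
R^{-n}\mathcal D_\eps(B_r)\leq\frac{C}{R^nd}\,\mathcal I_{3\eps}(B_{r'})\leq C\lambda^{1/2}X(3\eps,r'),
\]
while Lemma \ref{IbyD} gives
\[
\frac{\lambda^{-1/2}}{R^nd}\,\mathcal I_\eps(B_r)\leq C\lambda^{1/2}R^{-n}\mathcal D_{L\eps}(B_{r'})\leq C\lambda^{1/2}X(L\eps,r').
\]
Adding these inequalities, we get
\begin{equation}\label{Max-2}
X(\eps,r)\leq C_1\lambda^{1/2}\big[X(3\eps,r')+X(L\eps,r')\big],\qquad C_1\equiv C_1(n,\Lambda,\delta).
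\end{equation}
The ratios corresponding to the two pairs on the right are $6\lambda$ and $2L\lambda$. Both belong to $[\lambda,1/20]$.

For $\tau\in(0,1/20)$, let $\mathfrak M^\tau$ be the supremum of $\lambda^{-\beta}X(\eps,r)$ over all pairs with $\tau\leq\lambda\leq1/20$. It is finite by \eqref{Max-1}. Choose $\lambda_0\equiv\lambda_0(n,\Lambda,\delta,\beta)\leq1/(40L)$ such that
\[
2C_1(2L)^\beta\lambda_0^{1/2}\leq\tfrac12 .
\]
We use \eqref{Max-2} when $\lambda\leq\lambda_0$ and \eqref{Max-1} otherwise. This yields
\[
\mathfrak M^\tau\leq\tfrac12\mathfrak M^\tau+C\lambda_0^{-\beta}.
\]
Absorbing the first term and letting $\tau\to0$ proves \eqref{Maximal-est}.

For the last assertion, suppose that $B_\eps$ contains points $a\in\partial E$ and $b\in\partial G$, where $\eps\leq R/160$. For every $y\in B_\eps(a)$ we have $B_{4\eps}(y)\supset B_\eps(b)$. The density estimates therefore give $\mathcal I_{4\eps}(B_{R/2})\geq c\eps^{n+1}$. Taking $\beta=n+1$ and $r=R/2$, we obtain
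\[
c\left(\frac R\eps\right)^{1/2}\leq\left(\frac R{8\eps}\right)^{n+1}X\Big(4\eps,\frac R2\Big)\leq\mathfrak M_{n+1}(E,G)(x_0,R)\leq C(n,\Lambda,\delta).
\]
This bounds $\eps/R$ from below and completes the proof.
\end{proof}

\section{Strong maximum principle and Harnack inequalities}\label{section5}

\subsection{Separation of minimizers}

We prove Theorems \ref{Distance} and \ref{Connected} first, and then deduce Theorem \ref{SMP}.

\begin{proof}[Proof of Theorem \ref{Distance}]
Let $\delta_0$ be given by Lemma \ref{propagate}, and let $\gamma$ be given by Theorem \ref{Maximal} for $\delta=\delta_0$. Put
\[
\bar\rho:=\frac{\delta_0R}8,\qquad\kappa:=\frac{\gamma\delta_0}8,\qquad R_1:=\frac\eps\gamma\leq\bar\rho .
\]
The ball $B_{\gamma R_1}(x_0)$ meets both boundaries. By Theorem \ref{Maximal}, the pair is not $\delta_0$-separated in $B_{R_1}(x_0)$. Hence there are $\rho_0\in(0,R_1/2]$ and a $\rho_0$-regular point $y_0\in\partial E\cap B_{R_1}(x_0)$ with $\dist(y_0,\partial G)\leq\delta_0\rho_0$.

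Let $\rho_i:=2^i\rho_0$, and let $k$ be the first index with $\rho_k>\bar\rho$. For $i=0,\dots,k-1$, Lemma \ref{propagate} provides $\rho_{i+1}$-regular points $y_{i+1}\in\partial E$ with
\[
|y_{i+1}-y_i|<\frac{\rho_i}{\delta_0},\qquad\dist(y_{i+1},\partial G)\leq\delta_0\rho_0 .
\]
The lemma applies at each step. Indeed, $\rho_i\leq\bar\rho\leq\delta_0$ for $i<k$, and $\sum_{i<k}\rho_i/\delta_0\leq R/4$. Thus $y_i\in B_{3R/8}(x_0)$ and $B_{\rho_i/\delta_0}(y_i)\subset B_{R/2}(x_0)$.

The point $x:=y_k$ is $\kappa R$-regular, and $\dist(x,\partial G)\leq\delta_0\rho_0\leq\eps/\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Connected}]
Write $B=B_R(x_0)$. Closures and boundaries are taken in $B$.

\emph{Step 1. Each component $\Sigma$ of $\Reg E$ bounds a minimizer.}

For $\phi\in C_c^1(B)$, Stokes' theorem gives
\[
\int_\Sigma(\nu_i\partial_l\phi-\nu_l\partial_i\phi)\dd\Hn=0\qquad(1\leq i,l\leq n+1),
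\]
provided that $\phi$ vanishes near $\Sing E$. By \eqref{cutoff}, this restriction can be dropped. Hence the measure $D1_E\res\Sigma$ is curl free in $B$, and it equals $Dg$ for some $g\in BV_{\rm loc}(B)$.

The function $g$ is locally constant off $\overline\Sigma$, and $g-1_E$ is locally constant near $\Sigma$. Since $\Sigma$ is connected, we may normalize $g=1_E$ near $\Sigma$. Every component of $B\setminus\overline\Sigma$ has a boundary point on $\Sigma$, because $B\setminus\Sing E$ is connected. Thus $g$ takes only the values $0$ and $1$.

We call the open sets $\{g=1\}\setminus\overline\Sigma$ and $\{g=0\}\setminus\overline\Sigma$ the sides of $\Sigma$. Both have boundary $\overline\Sigma$. The first is $\Phi$-minimizing by Lemma \ref{split}, and so is the second because $\Phi$ is even.

\emph{Step 2. Two distinct components $\Sigma_1$ and $\Sigma_2$ give an ordered pair.}

The connected set $\Sigma_2$ does not meet $\overline\Sigma_1$, so it lies in one side of $\Sigma_1$. Let $A_1$ be the other side. Likewise, let $A_2$ be the side of $\Sigma_2$ that does not contain $\Sigma_1$. Then
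\[
\partial(A_1\cap A_2)\subset(\overline\Sigma_1\cap\overline A_2)\cup(\overline\Sigma_2\cap\overline A_1)\subset\Sing E .
\]
The set $B\setminus\Sing E$ is connected and is not contained in $A_1\cap A_2$. Hence $A_1\cap A_2=\emptyset$. Therefore $A:=A_1$ and $G:=B\setminus\overline A_2$ are minimizers with $A\subset G$, $\partial A=\overline\Sigma_1$ and $\partial G=\overline\Sigma_2$. Moreover,
\begin{equation}\label{twosheets}
\Hn\res\partial A+\Hn\res\partial G\leq\Hn\res\partial E .
\end{equation}

\emph{Step 3. This pair is $\delta$-separated in $B$ for some $\delta\equiv\delta(n,\Lambda)$.}

Otherwise, after rescaling, there are triples $A_j,G_j,E_j$ of minimizers in $B_2$ that satisfy $A_j\subset G_j$ and \eqref{twosheets}, such that $0$ is $1$-regular for $A_j$ and $\dist(0,\partial G_j)\to0$. By Lemma \ref{known}(iii), their limits $A_\infty,G_\infty,E_\infty$ satisfy \eqref{twosheets} as well. By (R2), we have $0\in\Reg A_\infty\cap\partial G_\infty$, so Lemma \ref{onesmooth} gives $A_\infty=G_\infty$ near $0$. Then $2\Hn\res\partial A_\infty\leq\Hn\res\partial E_\infty$ near $0$, which is impossible.

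Theorem \ref{Maximal} now shows that $\Sigma_1$ and $\Sigma_2$ cannot both meet $B_{\gamma_0R}(x_0)$, where $\gamma_0:=\gamma(n,\Lambda,\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SMP}]
Let $\mathcal C:=\Reg E\cap\partial G$. By Lemma \ref{onesmooth}, we have $\mathcal C=\Reg G\cap\partial E$, and $E=G$ near $\mathcal C$. Thus $\mathcal C$ is open and closed in both regular sets, so it is a union of common components.

Fix $R\leq1$ with $B_R(x_0)\subset\Omega$, and apply Theorem \ref{Distance} with $\eps\to0$. By (R2), the resulting points accumulate at a point of $\mathcal C\cap\overline B_{R/2}(x_0)$. Since $R$ can be arbitrarily small, $x_0\in\overline{\mathcal C}$.

Next apply \eqref{localmax} to the indicator function of a component of $\Reg E$. It shows that every component meeting $B_{R/2}(x_0)$ has measure at least $cR^n$ in $B_R(x_0)$. By the upper area bound there are only finitely many such components. Hence $x_0$ lies in the closure of one component of $\mathcal C$.

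If $\Phi$ is even, Theorem \ref{Connected} shows that both regular sets coincide with $\mathcal C$ in $B_{\gamma_0R}(x_0)$. Thus $D1_E=D1_G$ in this ball, and $1_G-1_E$ is constant there. The constant is zero, because $E=G$ near $\mathcal C$.
\end{proof}

\subsection{Poincar\'e and Harnack inequalities on minimizers}

With Theorem \ref{Connected} available, we can follow the scheme of Bombieri and Giusti \cite{BG}.

\begin{proof}[Proof of Theorem \ref{Harnack}]
We may take $B_R(x_0)=B_1$. Put $s:=\gamma_0/2$. We first prove the relative isoperimetric inequality
\begin{equation}\label{reliso}
\min\big\{\Hn(S\cap B_{s/2}),\ \Hn((M\setminus S)\cap B_{s/2})\big\}^{\frac{n-1}n}\leq Cp
\end{equation}
for every $S\subset M$ with finite perimeter $p$ in $M$.

Let $m(t):=\Hn(S\cap B_t)$. Apply Lemma \ref{Sobolev}(i) to $1_S$ times a radial cut-off function. For almost every $t<1$, this gives
\[
m(t)^{\frac{n-1}n}\leq C_2\big(p+m'(t)\big).
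\]
If $m(s/2)^{(n-1)/n}>2C_2p$, then $(m^{1/n})'\geq1/(2nC_2)$ almost everywhere on $(s/2,s)$. In that case $m(s)\geq\eta:=(s/(4nC_2))^n$. The same argument applies to $M\setminus S$. In view of the upper area bound, it remains to show that $p\geq c$ whenever both $S$ and $M\setminus S$ have measure at least $\eta$ in $B_s$.

Suppose that this fails for minimizers $E_j\to E_\infty$ and sets $S_j\subset\Reg E_j$ with perimeters $p_j\to0$. As in Lemma \ref{mostregular}, take an open set $N\supset\Sing E_\infty\cap\overline B_s$ with $\Hn(\partial E_j\cap N)\leq\eta/2$ for all $j$. By Theorem \ref{Connected}, the compact set $\partial E_\infty\cap\overline B_s\setminus N$ lies in a connected, relatively open set $K\Subset\Reg E_\infty$.

For large $j$, the part of $\partial E_j$ near $K$ is a normal graph over $K$ that tends to zero in $C^1$. The portion of this graph over a fixed compact subset of $K$ contains $\partial E_j\cap B_s\setminus N$. The pull-backs of $1_{S_j}$ to $K$ have total variation tending to zero. Along a subsequence they converge in $L^1_{\rm loc}(K)$ to the constant $0$ or $1$. So $S_j$ or its complement has measure at most $\eta/2+o(1)$ in $B_s$. This contradiction proves \eqref{reliso}.

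Let $k$ be a median of $f$ on $M\cap B_{s/2}$. Minkowski's inequality, \eqref{reliso} and the coarea formula give
\[
\|(f-k)_+\|_{L^{\frac n{n-1}}(M\cap B_{s/2})}\leq\int_k^\infty\Hn(\{f>t\}\cap B_{s/2})^{\frac{n-1}n}\dd t\leq C\int_M|\nabla f|\dd\Hn .
\]
The same bound holds for $(f-k)_-$. This proves \eqref{Poincare} for every $\gamma_1\leq s/2$.

Now let $f$ be a nonnegative supersolution. By adding a constant, which we later send to zero, we may assume that $\inf f>0$. Test with $\phi^2\zeta_k^2/f$ and use \eqref{cutoff}. This gives
\[
\int_{M\cap B_r(y)}|\nabla\log f|^2\dd\Hn\leq Cr^{n-2}\qquad\text{whenever }B_{2r}(y)\subset B_1,
\]
where constants may now depend on $\Lambda_1$. By the Poincar\'e inequality, the mean oscillation of $\log f$ on $M\cap B_r(y)$ is bounded for all $y\in\partial E\cap B_{1/2}$ and $r\leq s/8$. On these balls $\Hn\res M$ is doubling, by Lemma \ref{known}(i). The John--Nirenberg inequality for doubling measures \cite[Chapter 3]{BB} therefore provides $\gamma_1\equiv\gamma_1(n,\Lambda)$, $q\in(0,1]$ and $\ell\in\R$ such that
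\[
\int_{M\cap B_{2\gamma_1}}e^{q|\log f-\ell|}\dd\Hn\leq C .
\]
In particular, $\int_{M\cap B_{2\gamma_1}}f^q\dd\Hn\leq Ce^{q\ell}$. The function $(\ell-\log f)_+$ is a bounded subsolution, so \eqref{localmax} gives $f\geq ce^\ell$ on $M\cap B_{\gamma_1}$. These two bounds imply \eqref{weakHarnack}. If $f$ is a bounded solution, then \eqref{localmax} also gives $f\leq Ce^\ell$ on $M\cap B_{\gamma_1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Entire}]
Part (i) follows from Theorem \ref{Connected} by letting $R\to\infty$.

For (ii), take any $R_j\to\infty$ and pass to a subsequence with $E/R_j\to E_\infty$ and $G/R_j\to G_\infty$. Both limit boundaries contain the origin. By Theorem \ref{SMP} and part (i), their regular sets coincide. Hence $E_\infty=G_\infty$, which proves (ii).

For (iii), we may assume that $0\in\partial E$. By translation invariance,
\[
f:=\nu_E\cdot e_{n+1}=(1+|Du|^2)^{-1/2}
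\]
is a positive solution of \eqref{Jacobi-eq}. If $\inf f>0$, then each $\partial_iu$ is a bounded entire solution of a uniformly elliptic equation in divergence form. It is then constant by the De Giorgi--Nash--Moser theory.

Suppose that $\inf f=0$. Since $f\leq f^q$, estimate \eqref{weakHarnack} gives
\[
R^{-n}\int_{\partial E\cap B_R}f\dd\Hn\to0\qquad\text{as }R\to\infty .
\]
By assumption, $|\nu_E\cdot e_i|\leq f\sup|\partial_iu|$ for $i\leq n-1$. Hence the indicator function of any blow-down of $E$ depends only on $x_n$, and the origin is a regular point of the blow-down. As in Step 3 of Lemma \ref{halfspace}, $E$ is a half-space. This contradicts $\inf f=0$, so $u$ is affine.
\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W.K. Allard, \textit{A characterization of the area integrand}, Symposia Mathematica XIV, Academic Press, London (1974), 429--444.

\bibitem{Alm} F.J. Almgren, \textit{Existence and regularity almost everywhere of solutions to elliptic variational problems among surfaces of varying topological type and singularity structure}, Ann. of Math. 87 (1968), 321--391.

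\bibitem{BB} A. Bj\"orn and J. Bj\"orn, \textit{Nonlinear Potential Theory on Metric Spaces}, European Mathematical Society, Z\"urich (2011).

\bibitem{BDM} E. Bombieri, E. De Giorgi and M. Miranda, \textit{Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche}, Arch. Ration. Mech. Anal. 32 (1969), 255--267.

\bibitem{BG} E. Bombieri and E. Giusti, \textit{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. 15 (1972), 24--46.

\bibitem{CGN} A. Chambolle, M. Goldman and M. Novaga, \textit{Plane-like minimizers and differentiability of the stable norm}, J. Geom. Anal. 24 (2014), 1447--1489.

\bibitem{CSV} E. Cinti, J. Serra and E. Valdinoci, \textit{Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces}, J. Differential Geom. 112 (2019), 447--504.

\bibitem{CvdM} U. Clarenz and H. von der Mosel, \textit{On surfaces of prescribed $F$-mean curvature}, Pacific J. Math. 213 (2004), 15--36.

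\bibitem{DPM} G. De Philippis and F. Maggi, \textit{Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law}, Arch. Ration. Mech. Anal. 216 (2015), 473--568.

\bibitem{Fig} A. Figalli, \textit{Regularity of codimension-1 minimizing currents under minimal assumptions on the integrand}, J. Differential Geom. 106 (2017), 371--391.

\bibitem{GT} D. Gilbarg and N.S. Trudinger, \textit{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, Berlin (1983).

\bibitem{Ilm} T. Ilmanen, \textit{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations 4 (1996), 443--467.

\bibitem{KuMi} T. Kuusi and G. Mingione, \textit{Universal potential estimates}, J. Funct. Anal. 262 (2012), 4205--4269.

\bibitem{MXZ} L. Ma, Q. Xiong and Z. Zhang, \textit{Universal potential estimates for mixed local and nonlocal nonlinear measure data problems}, arXiv preprint (October 2025).

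\bibitem{Mag} F. Maggi, \textit{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, Cambridge (2012).

\bibitem{MY} C. Mooney and Y. Yang, \textit{The anisotropic Bernstein problem}, Invent. Math. 235 (2024), 211--232.

\bibitem{Mor} F. Morgan, \textit{The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing}, Math. Ann. 289 (1991), 341--354.

\bibitem{Mos} M.P. Moschen, \textit{Principio di massimo forte per le frontiere di misura minima}, Ann. Univ. Ferrara Sez. VII 23 (1977), 165--168.

\bibitem{SV} O. Savin and E. Valdinoci, \textit{Regularity of nonlocal minimal cones in dimension 2}, Calc. Var. Partial Differential Equations 48 (2013), 33--39.

\bibitem{SSA} R. Schoen, L. Simon and F.J. Almgren, \textit{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals. I, II}, Acta Math. 139 (1977), 217--265.

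\bibitem{Sim83} L. Simon, \textit{Lectures on Geometric Measure Theory}, Australian National University, Canberra (1983).

\bibitem{Sim87} L. Simon, \textit{A strict maximum principle for area minimizing hypersurfaces}, J. Differential Geom. 26 (1987), 327--335.

\bibitem{SW} B. Solomon and B. White, \textit{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989), 683--691.

\bibitem{Wic} N. Wickramasekera, \textit{A sharp strong maximum principle and a sharp unique continuation theorem for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations 51 (2014), 799--812.

\end{thebibliography}

\end{document}
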